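\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\per}{per}

\begin{document}

\title{Spread Borsuk--Ulam and Tverberg theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zeros guaranteed by Borsuk--Ulam type theorems for joins of finite sets are spread in the sense of Talagrand. In particular, for fixed $d$ any $(r-1)(d+1)+1$ points of $\RR^d$ have a random Tverberg partition that puts $t$ prescribed points into prescribed parts with probability at most $((e+o(1))/r)^t$. The constant $e$ is optimal. For prime powers $r$ the bound holds for continuous maps, uniformly in $d$.

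This determines the order of the threshold for Tverberg's theorem in a random hypergraph, and for Tverberg's theorem with random lists. The method also gives a lower bound in Sierksma's problem, a spread projective Tverberg theorem, and a topological proof of Schrijver's permanent inequality.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the amount of freedom in Tverberg's theorem~\cite{tv}, by which any $(r-1)(d+1)+1$ points of $\RR^d$ can be split into $r$ parts whose convex hulls meet. For prime powers $r$ the theorem extends to continuous maps of a simplex, by B\'ar\'any--Shlosman--Sz\H{u}cs~\cite{bss}, \"Ozaydin~\cite{oz} and Volovikov~\cite{vol}. For other $r$ this extension fails in high dimensions, by Mabillard--Wagner~\cite{mw} and Frick~\cite{frick}.

The freedom has been measured in two ways. One is to count the partitions. Sierksma~\cite{sie} conjectured that there are always at least $((r-1)!)^d$ of them. Roughly the square root of this was proved by Vu\v{c}i\'c--\v{Z}ivaljevi\'c~\cite{vz} and Hell~\cite{hell07} for prime powers, and by Blagojevi\'c--Blagojevi\'c~\cite{bb} for general $r$; see also the very recent preprint~\cite{asym}. The other way is to impose constraints on the partition, as in Hell~\cite{hell08} and Engstr\"om~\cite{eng}. Karasev and Matschke~\cite{km} carried both kinds of results over to their projective Tverberg theorem.

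A notion of Talagrand~\cite{tal} combines the two points of view. It underlies the threshold theorem of Frankston--Kahn--Narayanan--Park~\cite{fknp} and many robust versions of existence theorems, see Pham--Sah--Sawhney--Simkin~\cite{psss}.

\begin{definition}
A random subset $x$ of a finite set is \emph{$q$-spread} if $\Pr(\tau\subseteq x)\le q^{|\tau|}$ for every set $\tau$.

Let $n=(r-1)(d+1)+1$ with $r\ge2$, $d\ge1$, and let $\Delta$ be the simplex with vertex set $[n]$. A \emph{Tverberg partition} of $f\colon\Delta\to\RR^d$ is a map $x\colon[n]\to[r]$ such that each part $x^{-1}(a)$ has at most $d+1$ elements and the images of the $r$ faces spanned by the parts have a common point. We identify $x$ with its graph in $[n]\times[r]$.
\end{definition}

A uniformly random map $[n]\to[r]$ is $(1/r)$-spread. We show that requiring it to be a Tverberg partition costs only a factor $e$, however the points are placed.

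\begin{theorem}[Spread Tverberg theorem]\label{spread-tv}
\begin{enumerate}
\item[(a)] If $r$ is a prime power, then every continuous map $\Delta\to\RR^d$ has an $(e/r)$-spread random Tverberg partition.
\item[(b)] For arbitrary $r$, every affine map $\Delta\to\RR^d$ has an $((e+o(1))/r)$-spread random Tverberg partition. Here $o(1)$ depends only on $d$ and $r$, and tends to $0$ as $r\to\infty$.
\end{enumerate}
\end{theorem}

The constant $e$ is best possible in every dimension (Remark~\ref{optimal}). As a consequence, Tverberg's theorem survives the random deletion of almost all simplices:

\begin{theorem}[Random Tverberg theorem]\label{random-tv}
There is an absolute constant $K$ with the following property. Fix $d$. Let $f\colon\Delta\to\RR^d$ be affine, or let $f$ be continuous and $r$ a prime power. Then each of the following holds with probability tending to $1$ as $r\to\infty$, uniformly in $f$.
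\begin{enumerate}
\item[(a)] If each $(d+1)$-subset of $[n]$ is admitted independently with probability $Ke^{d+1}r^{-d}\log r$, then $f$ has a Tverberg partition in which all parts of size $d+1$ are admitted.
\item[(b)] If each $i\in[n]$ receives a list $L_i\subseteq[r]$, every label entering every list independently with probability $K(\log r)/r$, then $f$ has a Tverberg partition $x$ with $x(i)\in L_i$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{remark}
At most $d$ parts of a Tverberg partition have fewer than $d+1$ elements. Both probabilities have the correct order in $r$ for \emph{every} $f$ (Remark~\ref{necessary}). Part~(a) is a geometric counterpart of the Johansson--Kahn--Vu theorem~\cite{jkv} on perfect matchings in random hypergraphs. Part~(b) is a counterpart of the palette sparsification theorem of Assadi--Chen--Khanna~\cite{ack}.
\end{remark}

Behind these results is a general topological statement.

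\begin{theorem}[Spread Borsuk--Ulam theorem]\label{spread-bu}
Let $n\ge1$, let $G=(\ZZ/p)^\alpha$ with $p$ prime act on disjoint sets $V_1,\ldots,V_n$ of size $r\ge2$, and let $R$ be a real representation of $G$ with $R^G=0$ and $\dim R\le n-1$. Put
\begin{equation}\label{eq:q}
q=\frac1r\Big(1+\frac1{r-1}\Big)^{(r-1)(n-1)/n}<\frac er .
\end{equation}
Then for every continuous $G$-map $\Phi\colon V_1*\cdots*V_n\to R$ there is a $q$-spread random facet of the join on which $\Phi$ has a zero.
\end{theorem}

The proof is by Morse theory on a space of product measures. The principle that a sparse set of simplices can be avoided by a whole family of points goes back to Gromov's overlap theorem~\cite{gromov}, see also Karasev~\cite{kar}. Our Morse function is modelled on the Bethe approximation of the permanent, studied by Vontobel~\cite{von} and Gurvits~\cite{gur}, in the fractional form of Chertkov--Yedidia~\cite{cy}. The main new step is a trace identity which bounds the index of its critical points from below.

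Section~\ref{sec:bu} contains the proof of Theorem~\ref{spread-bu}. Sections~\ref{sec:top} and~\ref{sec:all} treat the two parts of Theorem~\ref{spread-tv}, and Section~\ref{sec:random} deduces Theorem~\ref{random-tv}. The projective version is in Section~\ref{sec:proj}. In Section~\ref{sec:per} we derive Schrijver's inequality from the same lemma.

\vspace*{3mm}
\noindent{\bf Open problems.}
We do not settle Sierksma's conjecture. For three parts Corollary~\ref{count} gives $\frac89(\frac{16}9)^d$ partitions, against the conjectured $2^d$, and Remark~\ref{barrier} indicates why closing the gap needs a further idea.

Does Theorem~\ref{spread-tv}(b) hold with a constant independent of $d$ for all $r$? Are there spread versions of the colorful and transversal Tverberg theorems?

\section{Proof of the spread Borsuk--Ulam theorem}\label{sec:bu}

Let $V_1,\ldots,V_n$ be disjoint nonempty finite sets, for now of arbitrary sizes, and let $X=V_1*\cdots*V_n$. A \emph{weight} is a function $w\ge0$ on the faces of $X$, including the empty face. Put $\bar w(x)=\sum_{\tau\subseteq x}w(\tau)$.

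We begin by dualizing, as in~\cite{tal}. For a family $\TT$ of faces, maximize $\sum_{x\in\TT}\nu(x)$ subject to $\nu\ge0$ and $\sum_{x\supseteq\tau}\nu(x)\le q^{|\tau|}$ for all $\tau$. If no random member of $\TT$ is $q$-spread, then the maximum is less than $1$. Linear programming duality then gives a weight with
\begin{equation}\label{eq:cover}
\bar w(x)\ge1\quad\text{for all }x\in\TT,\qquad\qquad \sum_\tau w(\tau)q^{|\tau|}<1 .
\end{equation}
Adding a small constant on the facets, we may assume that $w$ is positive on all facets. If a group acts on $X$ preserving $\TT$, we may average and assume that $w$ is invariant.

Let $\Gamma$ be the product of the simplices of probability vectors on the $V_i$. We write its points as $\gamma=(\gamma_1,\ldots,\gamma_n)$, with coordinates $\gamma_v$ for the vertices $v$ of $X$. Fix $\theta$ with $1-\frac1n<\theta<1$. For $v\in V_i$ put
\[
a_v(\gamma)=\gamma_v\prod_{u\in V_i\setminus v}(1-\gamma_u)^{-\theta},
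\]
where $a_v=0$ if $\gamma_v=0$. Since $\prod_{u\in V_i\setminus v}(1-\gamma_u)\ge\gamma_v$, we have $\gamma_v\le a_v\le\gamma_v^{1-\theta}$. In particular $a_v$ is continuous. Define
\[
\Psi(\gamma)=\sum_\tau w(\tau)\prod_{v\in\tau}a_v(\gamma),
\]
and, for $c>0$ and $0<\eps<\frac14$,
\[
U=\{\gamma:\Psi(\gamma)<c\},\qquad Z=\{\gamma:\gamma_v\ge1-\eps\text{ for some }v\}.
\]

\begin{lemma}\label{key}
Suppose that $w$ is positive on all facets and $\eps$ is sufficiently small. Then for $j\le n-1$ every map $(D^j,\partial D^j)\to(U,U\cap Z)$ is homotopic in $U$, relative to $\partial D^j$, to a map into $Z$.
\end{lemma}

\begin{proof}
We may assume that all $|V_i|\ge2$, since otherwise $Z=\Gamma$.

\emph{Step 1: the derivative.} Suppose that $\gamma_i$ is not a vertex of its simplex. For vectors $\xi,\zeta$ supported on the support of $\gamma_i$ and with coordinate sum zero, put
\[
B_i(\xi,\zeta)=\sum_uh_u\xi_u\zeta_u,\qquad h_u=\frac1{\gamma_u}-\frac\theta{1-\gamma_u}.
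\]
This form is positive definite (compare~\cite{von}). Indeed, let $\sigma=\sum_u\xi_u^2/\gamma_u$. The Cauchy--Schwarz inequality gives
\[
\xi_u^2=\Big(\sum_{u'\ne u}\xi_{u'}\Big)^2\le(1-\gamma_u)\Big(\sigma-\frac{\xi_u^2}{\gamma_u}\Big),
\]
that is, $\xi_u^2/(1-\gamma_u)\le\gamma_u\sigma$. Summing over $u$ yields $B_i(\xi,\xi)\ge(1-\theta)\sigma$.

Let $v$ be in the support of $\gamma_i$ and let $e_v$ be its basis vector. Then
\begin{equation}\label{eq:der}
\partial_\xi\log a_v=B_i(e_v-\gamma_i,\xi),
\end{equation}
because both sides equal $\xi_v/\gamma_v+\theta\sum_{u\ne v}\xi_u/(1-\gamma_u)$.

\emph{Step 2: the index.} Suppose that no $\gamma_i$ is a vertex and that $\gamma$ is a critical point of $\Psi$ restricted to the open face of $\Gamma$ containing $\gamma$. We claim that the Hessian of this restriction has at least $n$ negative eigenvalues. After deleting the vertices outside the support, we may assume that $\gamma$ is interior to $\Gamma$.

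Choose a random face $\tau$ with probability $w(\tau)\prod_{v\in\tau}a_v/\Psi$. Let $\mu_i$ be the vector with coordinates $\Pr(v\in\tau)$, $v\in V_i$, and let $m_i>0$ be the sum of its coordinates. For a tangent vector $\xi=(\xi_1,\ldots,\xi_n)$ put
\[
L_\tau(\xi)=\sum_i\sum_{v\in\tau\cap V_i}B_i(e_v-\gamma_i,\xi_i).
\]
By~\eqref{eq:der},
\[
\frac{\partial_\xi\Psi}\Psi=\EE\,L_\tau(\xi)=\sum_iB_i(\mu_i-m_i\gamma_i,\xi_i).
\]
Since $B_i$ is positive definite, $\mu_i=m_i\gamma_i$ at a critical point.

Differentiate $\Psi$ a second time along the line $\gamma+t\xi$. The terms in which $B_i$ is differentiated sum to zero, because their first argument averages to $\mu_i-m_i\gamma_i=0$. What remains is
\[
\frac{\partial_\xi^2\Psi}\Psi=\EE\,L_\tau(\xi)^2-\beta(\xi),\qquad \beta(\xi)=\sum_im_iB_i(\xi_i,\xi_i).
\]
With respect to the Euclidean structure $\beta$, the functional $L_\tau$ is represented by the vector whose $i$-th component is $(e_v-\gamma_i)/m_i$ if $\tau\cap V_i=\{v\}$, and $0$ if $\tau\cap V_i=\emptyset$. Hence the trace of the positive semidefinite form $\EE L_\tau^2$ with respect to $\beta$ is
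\begin{align*}
\sum_i\sum_{v\in V_i}\gamma_vB_i(e_v-\gamma_i,e_v-\gamma_i)
&=\sum_i\sum_{u\in V_i}h_u\gamma_u(1-\gamma_u)\\
&=\sum_i(|V_i|-1-\theta)=\dim\Gamma-\theta n .
\end{align*}
This is less than $\dim\Gamma-n+1$. So at most $\dim\Gamma-n$ eigenvalues of $\EE L_\tau^2$ are at least $1$, and the claim follows.

\emph{Step 3: the boundary of $Z$.} Suppose that $\gamma_v=1-\eps$ with $v\in V_i$, and let $\xi=e_v-\gamma_i$. We claim that $\partial_\xi\Psi<0$ if $\eps$ is small enough.

As a function of $\gamma_i$ we have $\Psi=c_0+\sum_{u\in V_i}c_ua_u$. The coefficients $c_u$, $u\in V_i$, lie between the least weight of a facet and $\sum_\tau w(\tau)$, since $\gamma_{u'}\le a_{u'}\le1$ for all vertices $u'$. Put $\eta_v=1/\gamma_v-\theta$ and $\eta_u=\theta\gamma_u/(1-\gamma_u)$ for $u\ne v$. Then $h_u\xi_u=\eta_u-1$ on the support of $\gamma_i$. So~\eqref{eq:der} gives
\[
\partial_\xi a_u=a_u(\eta_u-\bar\eta),\qquad\bar\eta=\sum_{u\in V_i}\gamma_u\eta_u .
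\]
Here $\eta_v-\bar\eta=O(\eps)$, whereas $\eta_u-\bar\eta=-(1-\theta)+O(\eps)$ for $u\neq v$. Moreover $a_v\le1$ and $\sum_{u\ne v}a_u\ge\eps^{-\theta}\sum_{u\ne v}\gamma_u=\eps^{1-\theta}$. The negative terms therefore dominate, uniformly in $\gamma$.

\emph{Step 4: the flow.} Let $S$ be the product of the unit spheres of the spaces $\RR^{V_i}$. Map $S$ onto $\Gamma$ by $\gamma_v=z_v^2$; the nonnegative square root is a continuous section. Let $\tilde\Psi$ and $\tilde Z$ be the pullbacks of $\Psi$ and $Z$. The function $\tilde\Psi$ is smooth near the compact set $C=\{z:z_v^2\le1-\eps\text{ for all }v\}$, and it has two properties.
\begin{itemize}
\item[(i)] At each critical point in $C$ its Hessian has at least $n$ negative eigenvalues. This is Step~2, since the subspheres spanned by the support of the point are local coordinates on the corresponding open face of $\Gamma$.
\item[(ii)] If $z\in C$ and $z_v^2=1-\eps$, then $z_v^2$ increases strictly along $-\nabla\tilde\Psi$. This is Step~3, since the gradient of $z_v^2$ projects to $4\gamma_v(e_v-\gamma_i)$.
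\end{itemize}

Lift the given map to $g\colon D^j\to S$, and choose $\delta>0$ with $\tilde\Psi\circ g<c-3\delta$. By compactness, (i) and (ii) persist under perturbations that are $C^2$-small on $C$. Choose such a perturbation $\Psi'$ which is a Morse function and satisfies $|\Psi'-\tilde\Psi|<\delta$ on $C$.

A trajectory of $-\nabla\Psi'$ starting outside $\tilde Z$ either reaches $\tilde Z$, or converges to a critical point without reaching $\tilde Z$. Let $\Sigma$ be the set of starting points of the second kind. By~(ii), $\Sigma$ is closed, and the time needed to reach $\tilde Z$, taken to be $0$ on $\tilde Z$, is continuous on $S\setminus\Sigma$. By~(i), $\Sigma$ is a finite union of stable manifolds of codimension at least $n>j$.

So a small homotopy relative to $\partial D^j$ moves $g$ off $\Sigma$ and keeps $\tilde\Psi\circ g<c-2\delta$. Now let each point flow until it reaches $\tilde Z$. This fixes $\partial D^j$. Since $\Psi'$ decreases, $\tilde\Psi$ stays below $c$. Projecting to $\Gamma$ completes the proof.
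\end{proof}

Define $\rho\colon Z\to X$ by giving the vertex $v$ a barycentric coordinate proportional to $\max(0,\gamma_v-1+2\eps)$. As $\eps<\frac14$, at most one vertex of each $V_i$ is used, so $\rho$ is well defined and continuous.

\begin{lemma}\label{round}
If $c<(1-2\eps)^n$ and $\gamma\in U\cap Z$, then $\rho(\gamma)$ lies in a facet $x$ with $\bar w(x)<1$.
\end{lemma}

\begin{proof}
Choose a random facet $x$ from the product measure $\gamma$. It contains $\rho(\gamma)$ with probability at least $(1-2\eps)^n>c$. On the other hand, $\EE\,\bar w(x)=\sum_\tau w(\tau)\prod_{v\in\tau}\gamma_v\le\Psi(\gamma)<c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spread-bu}]
Let $\TT$ be the family of closed facets on which $\Phi$ has a zero. If the theorem fails, there is an invariant weight, positive on facets, that satisfies~\eqref{eq:cover}.

At the barycenter $o$ of $\Gamma$ every $a_v$ equals $\frac1r(1+\frac1{r-1})^{(r-1)\theta}$. This tends to $q$ as $\theta\to1-\frac1n$, so we can choose $\theta$ and $c$ with $\Psi(o)<c<1$. Take $\eps$ small enough for both lemmas. The sets $U$ and $Z$ are invariant, and $o$ is a fixed point.

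Let $E$ be the $n$-fold join of $G$, a free $G$-complex of dimension $n-1$. Start with the constant map $E\to\{o\}\subset U$. Apply Lemma~\ref{key} skeleton by skeleton, to one simplex in each orbit, and extend each homotopy equivariantly over $E$. This produces a $G$-map $g\colon E\to U\cap Z$. By Lemma~\ref{round}, each value of $\rho g$ lies in a facet outside $\TT$. So $\Phi\rho g\colon E\to R$ has no zero.

But $E$ is $(n-2)$-connected, and the unit sphere of $R$ has dimension at most $n-2$ and no fixed point. By the theorem of \"Ozaydin~\cite{oz} and Volovikov~\cite{vol}, no $G$-map from $E$ to such a sphere exists.
\end{proof}

\section{A spread topological Tverberg theorem}\label{sec:top}

Here is a slightly sharper form of Theorem~\ref{spread-tv}(a).

\begin{theorem}\label{top}
Let $r$ be a prime power and $n=(r-1)(d+1)+1$. Every continuous map $f\colon\Delta\to\RR^d$ has a $q$-spread random Tverberg partition, with $q$ as in~\eqref{eq:q}.
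\end{theorem}

\begin{remark}\label{optimal}
Sierksma's example, with $r-1$ points near each vertex of a simplex and one point at its center, has $r!\,((r-1)!)^d$ labelled Tverberg partitions. If one of its random Tverberg partitions is $q'$-spread, then $(q')^n\,r!\,((r-1)!)^d\ge1$. By Stirling's formula $q'\ge(e-o(1))/r$ as $r\to\infty$, uniformly in $d$.
\end{remark}

\begin{proof}
Call a finite set in $\RR^d$ \emph{generic} if two conditions hold. First, any $d+1$ of its points are affinely independent. Second, $\sum_a(d+1-|S_a|)\le d$ whenever $S_1,\ldots,S_r$ are disjoint subsets of size at most $d+1$ whose affine hulls have a common point. Generic sets are dense; see~\cite[Section~1]{bb}.

Suppose first that $f$ is affine on the simplices of a subdivision of $\Delta$ and maps its vertices bijectively to a generic set. Let $\sigma_1,\ldots,\sigma_r$ be disjoint faces of $\Delta$ whose images meet. By Carath\'eodory's theorem and genericity,
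\[
\sum_a\min(|\sigma_a|,d+1)\ge r(d+1)-d=n .
\]
So these faces cover $[n]$ and have at most $d+1$ vertices each.

We use the standard test map. Let $X$ be the join of the sets $V_i=\{i\}\times[r]$, with $[r]$ identified with $G=(\ZZ/p)^\alpha$. A point of $X$ is a formal convex combination $\sum_at_ay_a$ of points $y_1,\dots,y_r$ in disjoint faces of $\Delta$. Send it to
\begin{equation}\label{eq:test}
\Phi=\big(t_a,\,t_af(y_a)\big)_{a\in[r]}\ \in\ R=(\RR^{d+1})^r/\text{diagonal}.
\end{equation}
This is a $G$-map, $R^G=0$, and $\dim R=n-1$. The facets on which $\Phi$ has a zero are Tverberg partitions, so Theorem~\ref{spread-bu} applies.

A general $f$ is a uniform limit of maps of the above kind. The $q$-spread distributions on maps $[n]\to[r]$ form a compact set, and a partition which is Tverberg for infinitely many of the approximating maps is Tverberg for $f$. So any limit of the distributions works for $f$.
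\end{proof}

Each labelled partition has probability at most $q^n$, and there are $r!$ labellings. This gives:

\begin{corollary}\label{count}
If $r$ is a prime power, then every continuous map $\Delta\to\RR^d$ has at least
\[
\frac1{(r-1)!}\left(\frac{(r-1)^{r-1}}{r^{r-2}}\right)^{(r-1)(d+1)}
\]
unlabelled Tverberg partitions.
\end{corollary}

\begin{remark}
The bound of~\cite{vz,hell07} for $r=p^\alpha$ is $\frac1{(r-1)!}(\frac r{\alpha+1})^{\lceil(r-1)(d+1)/2\rceil}$. For $r=3$ the base of the exponential in $d$ thus rises from $3/2$ to $16/9$. In general Corollary~\ref{count} is Sierksma's number times $\kappa_r^{d+1}$, where $\kappa_r\sim e^{3/2}/\sqrt{2\pi r}$. The full text of~\cite{asym} was not available to us, so we make no comparison with its constants.
\end{remark}

\section{A spread Tverberg theorem for any number of parts}\label{sec:all}

To prove Theorem~\ref{spread-tv}(b) we let a group of prime order permute most of the labels. The idea of keeping the remaining labels fixed and using convexity for them appears in~\cite{bb}. Here we confine each of those parts to a small random set.

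By the limit argument of Section~\ref{sec:top}, we may assume that the $n$ points are generic, and we identify them with $[n]$. Put $k=d+1$. Let $p\le r$ be an odd prime and $s=r-p$. Let $C$ be the set of all $y\in\RR^d$ such that every closed half-space containing $y$ contains at least $p$ of the points. It is convex, and nonempty by the center point theorem.

\begin{lemma}\label{pools}
Let $Y_1,\ldots,Y_s\subseteq[n]$ be disjoint sets such that $C$ lies in the interior of each $\conv Y_j$. Then there is a random Tverberg partition $x$ such that $x^{-1}(p+j)\subseteq Y_j$ for all $j$, and $x\cap([n]\times[p])$ is $(e/p)$-spread.
\end{lemma}

\begin{proof}
Let $X$ be the join of the $n$ sets $\{i\}\times[p]$, with the action of $G=\ZZ/p$. Let $\TT$ consist of the faces $x\cap([n]\times[p])$, where $x$ runs over the Tverberg partitions with $x^{-1}(p+j)\subseteq Y_j$ for all $j$. Suppose the lemma fails. Take an invariant weight, positive on facets, that satisfies~\eqref{eq:cover} with $q=e/p$. Choose $\theta$ and $c$ with $\Psi(o)<c<1$.

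\emph{The family.} Triangulate $\conv Y_j$ by a complex $T_j$ with vertices in $Y_j$. The product $T=T_1\times\cdots\times T_s$ is a ball of dimension $sd$. Let $E$ be the join of $(p-1)k+1$ copies of $G$.

Decompose $E\times T$ into products of a simplex of $E$ with simplices of the barycentric subdivisions of the $T_j$. Such a cell determines a chain of simplices of each $T_j$; let $\sigma_j$ be its smallest member. Call the points outside $\sigma_1\cup\cdots\cup\sigma_s$ \emph{available} for the cell. If there are $n'$ of them, then the dimension of the cell is at most
\[
(p-1)k+\sum_j(k-|\sigma_j|)=n'-1 .
\]
A point available for a face of a cell is available for the cell.

To each cell assign the set of $\gamma\in U$ such that $\gamma_i$ is uniform for every unavailable $i$. Freezing these factors turns $\Psi$ into a function of the same form on $n'$ factors, again with positive weights on facets, and $\theta>1-1/n'$. So Lemma~\ref{key} applies to each of these finitely many sets, with a common small $\eps$, which we also take small enough for Lemma~\ref{round}.

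Deform the constant map with value $o$ equivariantly, skeleton by skeleton, keeping each cell in its assigned set. Compose the result with $\rho$. We obtain a $G$-map $g\colon E\times T\to X$ with two properties: on each cell it uses only available points, and each of its values lies in a facet with $\bar w<1$.

\emph{The test map.} For $b\in T_j$ with barycentric coordinates $b_v$, let $y(b)$ and $\pi(b)$ be the points of $T_j$ with coordinates proportional to
\[
\max\Big(0,\,b_v-\frac1{2k}\Big)\qquad\text{and}\qquad\min\Big(b_v,\frac1{2k}\Big),
\]
respectively. Both maps are continuous and preserve every simplex of $T_j$. The smallest member of the chain determined by $\pi(b)$ is $\{v:b_v\ge\frac1{2k}\}$, and it contains $y(b)$.

For $\omega\in E$ and $b=(b_1,\ldots,b_s)\in T$ put $z=g(\omega,\pi(b_1),\ldots,\pi(b_s))$. Then $z$ uses no vertex of the smallest simplices containing $y(b_1),\ldots,y(b_s)$. Let $\bar z\in\RR^d$ be the convex combination of the given points obtained from $z$ by forgetting labels. Let $\Phi\colon X\to R$ be the map~\eqref{eq:test} for $p$ labels, so that $\dim R=(p-1)k$. Define
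\[
F(\omega,b)=\big(\Phi(z),\ y(b_1)-\bar z,\ \ldots,\ y(b_s)-\bar z\big)\in R\oplus\RR^{sd}.
\]
If $\Phi(z)=0$, then $\bar z$ lies in the convex hulls of $p$ disjoint sets of points, so $\bar z\in C$. If $b\in\partial T$, then some $y(b_j)$ lies in $\partial T_j$, which misses $C$. Hence $F$ has no zero on $E\times\partial T$.

Fix $y_0\in C$. Deform $\bar z$ linearly to $y_0$, then each $y(b_j)$ to $b_j$, then $\Phi(z)$ to $0$. These homotopies are equivariant. They create no zero on $E\times\partial T$, because $C$ is convex and $y$ preserves simplices. So $F$ pulls back the equivariant Thom class of $R\oplus\RR^{sd}$ to
\[
e(R)\times[T,\partial T]\ \in\ H^{(p-1)k}(E/G;\FF_p)\otimes H^{sd}(T,\partial T;\FF_p).
\]
The Euler class $e(R)$ is nonzero in $H^*(BG;\FF_p)$ because $R^G=0$. It stays nonzero on $E/G$ because $E$ is $((p-1)k-1)$-connected. Therefore $F$ has a zero.

At this zero, the $p$ parts of $z$ and the smallest simplices containing the $y(b_j)$ are $r$ disjoint sets whose convex hulls meet. By genericity they form a Tverberg partition, so the smallest face of $X$ containing $z$ belongs to $\TT$. Every facet containing $z$ then has $\bar w\ge1$, a contradiction.
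\end{proof}

\begin{proof}[Proof of Theorem~\ref{spread-tv}(b)]
Fix $d$ and let $r$ be large. Take for $p$ the largest prime not exceeding $r$. Then $s=o(r)$ by the prime number theorem.

By the $\eps$-net theorem of Haussler--Welzl~\cite{hw}, there is $M=M(d)$ with the following property. For any finite set $Y\subset\RR^d$ with $|Y|\ge M$, a uniformly random $M$-subset of $Y$ meets, with probability at least $\frac12$, all open half-spaces that contain at least $|Y|/(4k)$ points of $Y$. Choose $Y_1,\ldots,Y_s$ successively. Let each be a random $M$-subset of the points not yet used, conditioned on this event.

For large $r$ we have $p-d-sM\ge n/(4k)$. So $Y_j$ meets every open half-space containing at least $p-d$ of the $n$ points. A hyperplane contains at most $d$ of the points, and it follows that $C$ lies in the interior of $\conv Y_j$. Also $sM\le n/2$. Hence, given the earlier sets, $t\ge1$ prescribed points lie in $Y_j$ with probability at most $2(2M/n)^t\le(4M/n)^t$.

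Apply Lemma~\ref{pools} to these random sets. Put $\Lambda=\max(1,4Mp/(en))$, which is bounded in terms of $d$. Suppose $\tau\subseteq[n]\times[r]$ has $t$ elements, of which $t'$ have a label greater than $p$. The resulting partition contains $\tau$ with probability at most $(e/p)^t\Lambda^{t'}$.

Finally, permute the $r$ labels uniformly at random. We need only consider sets $\tau$ that use each label at most $k$ times. Any $l$ given labels all come from the last $s$ labels with probability at most $(s/r)^l$. Expanding the product over the at most $t$ labels of $\tau$, we obtain
\[
\Pr(\tau\subseteq x)\le\Big(\frac ep\Big)^t\Big(1+\frac sr\,\Lambda^k\Big)^t=\Big(\frac{e+o(1)}r\Big)^t .\qedhere
\]
\end{proof}

\section{A random Tverberg theorem}\label{sec:random}

We use the theorem of Frankston--Kahn--Narayanan--Park~\cite{fknp} in the following form. There is an absolute constant $K_0$ such that if $x$ is a $q$-spread random subset of a finite set and always $|x|\le\ell$, then a random subset that includes each element independently with probability $\min(1,K_0q\log\ell)$ contains a possible value of $x$, with probability tending to $1$ as $\ell\to\infty$.

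\begin{remark}\label{necessary}
In Theorem~\ref{random-tv}(a), the parts with fewer than $d+1$ elements cover at most $d^2$ points. Suppose sets are admitted with probability $c\,r^{-d}\log r$ for a small $c=c(d)>0$. The usual second moment computation shows that, with high probability, more than $d^2$ points lie in no admitted set. In~(b), if $K<1$ then with high probability some list is empty. So both orders of magnitude are necessary for every $f$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{random-tv}]
Let $x$ be the $q$-spread random Tverberg partition of Theorem~\ref{spread-tv}, with $q=(e+o(1))/r$. Part~(b) follows from the quoted theorem with ground set $[n]\times[r]$ and $\ell=n$.

For~(a), consider the set of parts of $x$ of size $d+1$, as a random subset of $\binom{[n]}{d+1}$. It has at most $r$ elements. Given $t$ disjoint $(d+1)$-sets, there are at most $r^t$ ways to label them, and each labelling occurs with probability at most $q^{t(d+1)}$. So this random subset is $rq^{d+1}$-spread. Since $rq^{d+1}\le2e^{d+1}r^{-d}$ for large $r$, the quoted theorem applies with $\ell=r$.
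\end{proof}

\begin{remark}
For prime powers $r$ the proof of~(b) is uniform in $d$: lists of expected size $eK_0\log n$ suffice as $n\to\infty$.
\end{remark}

\section{A spread projective Tverberg theorem}\label{sec:proj}

The projective Tverberg theorem of~\cite{km} interpolates between Tverberg's theorem and its dual version for hyperplanes. It inherits all of the above for prime powers.

\begin{theorem}
Let $r$ be a prime power, let $V\subset\RR P^d$ be a projective subspace of dimension $v<d$, and put $D=(d-v)(v+1)$. Any $n=(D+1)(r-1)+1$ points of $\RR P^d$ have a $q$-spread random partition into $r$ labelled parts, with $q$ as in~\eqref{eq:q}, each value of which has the following property. There is a subspace $W$ of dimension $d-v-1$ such that, for all hyperplanes $H_1\supseteq V$ and $H_2\supseteq W$, both closed pieces into which they cut $\RR P^d$ meet every part.
\end{theorem}

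\begin{remark}
As in~\cite{km}, if $H_1=H_2$ then the two pieces are $H_1$ and $\RR P^d$. Corollary~\ref{count} and Theorem~\ref{random-tv} follow for these partitions as before, with $D$ in place of $d$.
\end{remark}

\begin{proof}
In \cite[Sections~2 and~3]{km} the points are used to define continuous maps $f_\eps\colon\Delta\to\RR^D$ for $\eps>0$. It is shown there that a partition which is Tverberg for $f_\eps$ for arbitrarily small $\eps$ has the stated property. Apply Theorem~\ref{top} to $f_{1/m}$ and take a limit point of the distributions as $m\to\infty$.
\end{proof}

\section{Schrijver's inequality}\label{sec:per}

The base in Corollary~\ref{count} is the one in Schrijver's bound~\cite{sch} for perfect matchings. The reason is that his inequality, the case $\theta=1$ below, also follows from Lemma~\ref{key}.

\begin{theorem}\label{schrijver}
Let $A$ be a doubly stochastic $n\times n$ matrix, $n\ge2$, and let $1-\frac1n\le\theta\le1$. Then
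\[
\per\big(A_{ij}(1-A_{ij})^\theta\big)\ \ge\ \prod_{i,j}(1-A_{ij})^\theta .
\]
\end{theorem}

\begin{remark}\label{barrier}
With $\theta=1-\frac1n$ this says that an $r$-regular bipartite graph on $n+n$ vertices has at least $q^{-n}$ perfect matchings, for the same $q$ as in~\eqref{eq:q}. By Schrijver--Valiant~\cite{sv} this exponential rate is optimal for each $r$. An argument reaching Sierksma's bound would therefore have to use the symmetry more deeply than Lemma~\ref{key} does.
\end{remark}

\begin{proof}
By continuity we may assume that $A$ is positive and $1-\frac1n<\theta<1$. Put $M_{ij}=A_{ij}(1-A_{ij})^\theta$ and $P=\prod_{i,j}(1-A_{ij})^\theta$, and suppose that $\per M<P$.

Let $\alpha\ne\gamma$ be probability vectors with the same support. By~\eqref{eq:der} and positive definiteness, $\sum_j\alpha_j\log a_j$ increases strictly along the segment from $\gamma$ to $\alpha$. Thus
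\begin{equation}\label{eq:max}
\prod_ja_j(\gamma)^{\alpha_j}<\prod_ja_j(\alpha)^{\alpha_j}.
\end{equation}
Using this also with $\alpha$ and $\gamma$ exchanged, we see that $a(\alpha)$ and $a(\gamma)$ are not proportional. So $\gamma\mapsto a(\gamma)/\sum_ja_j(\gamma)$ is an injective self-map of the simplex that preserves every face, and hence a homeomorphism.

Let $V_i=\{i\}\times[n]$. For $b$ in the simplex $\Delta$ on $[n]$, define $\gamma(b)\in\Gamma$ by requiring $a_{(i,j)}=\lambda_ib_jM_{ij}$ for suitable $\lambda_i>0$. This depends continuously on $b$. For interior $b$, apply~\eqref{eq:max} with $\alpha$ the $i$-th row of $A$ to get
\[
\lambda_i\prod_jb_j^{A_{ij}}\le\prod_j(1-A_{ij})^{-\theta}.
\]
Multiplying over $i$ gives $\prod_i\lambda_i\prod_jb_j\le1/P$, which is trivially true for $b\in\partial\Delta$ as well.

Give weight $1$ to the facets of $X$ that are permutations, a small positive weight to the other facets, and weight $0$ to all other faces. The permutations contribute $\per M\prod_i\lambda_i\prod_jb_j\le\per M/P<1$ to $\Psi(\gamma(b))$. So $\gamma$ maps $\Delta$ into $U$ for some $c<1$.

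Deform $\gamma$ into $Z$ face by face. On the face of $\Delta$ spanned by $J\subseteq[n]$, use Lemma~\ref{key} for the sets $\{i\}\times J$. Compose the result with $\rho$ and with the simplicial map $X\to\Delta$, $(i,j)\mapsto j$. We obtain a self-map of $\Delta$ that preserves every face. By Lemma~\ref{round} its image lies in $\partial\Delta$, which is impossible.
\end{proof}

\end{document}
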